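\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\epsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Negative curvature without area minimizing surfaces]{Cartan--Hadamard 3-Manifolds without Area Minimizing Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete metric of negative sectional curvature on $\BR^3$ which contains no properly embedded area minimizing surface and no properly embedded least area plane. Its curvature decay can be arbitrarily close to quadratic, and its volume growth arbitrarily close to cubic. We also show that the absence of such surfaces is generic among Cartan--Hadamard $3$-manifolds.
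\end{abstract}

\maketitle

\section{Introduction}

A Cartan--Hadamard manifold is a complete, simply connected Riemannian manifold with sectional curvature $K\leq 0$. All of its geodesics minimize length. The corresponding existence question for area is the weakest form of the asymptotic Plateau problem, because nothing is prescribed at infinity:

\medskip
{\em Does every Cartan--Hadamard manifold contain a complete area minimizing hypersurface?}
\medskip

Many positive answers are known under additional hypotheses. Anderson found area minimizing hypersurfaces in $\BH^n$, and least area planes in $\BH^3$, with prescribed asymptotic boundary \cite{An1,An2}. The first result was extended to metrics bi-Lipschitz to one of pinched negative curvature by Bangert and Lang \cite{BL}, and to Gromov hyperbolic manifolds of bounded geometry by Lang \cite{La}. The second was extended to cocompact metrics on $\BH^3$ by Gabai and Soma \cite{Ga,So}. Casteras, Holopainen and Ripoll \cite{CHR}, and Ripoll and Tomi \cite{RT}, treated classes of Cartan--Hadamard manifolds whose curvature may be unbounded. In $\BH^2\times\BR$, Coskunuzer \cite{Co1,Co2} studied which curves at infinity bound area minimizing surfaces, and showed that many do not.

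None of these works gives a manifold in which {\em every} curve fails. Nor does the example of Borb\'ely \cite{Bo,ATU}, where convexity at infinity breaks down: it contains totally geodesic planes, and these minimize area. The theorems known to us which exclude all area minimizing hypersurfaces from a contractible manifold rely on positive curvature, e.g. \cite{SY,CCE,DJX}. To our knowledge the question above has been open in every dimension $n\geq 3$. We show that the answer is no.

Let $S_r$ and $B_r$ be the sphere and the open ball of radius $r$ about the origin. Our main result is the following.

\begin{thm}\label{main}
Let $\omega:[0,\infty)\to(0,\infty)$ be continuous with $\omega(r)\to\infty$. There is a smooth complete metric on $\BR^3$ with $K<0$ such that:
\begin{itemize}
\item There is no properly embedded area minimizing surface, and no properly embedded least area plane.
\item For each $R$ there is $T$ such that every compact area minimizing surface, and every embedded least area disk, with boundary outside $\overline{B}_T$ is disjoint from $B_R$.
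\item For all large $r$, we have $K\geq-\omega(r)/r^2$ on $S_r$, and $\Area(S_r)\leq\omega(r)r^2$.
\end{itemize}
\end{thm}

Thus solutions of the Plateau problem escape to infinity whenever their boundaries do, however the boundaries are chosen. Taking $\omega(r)=\log(2+r)$, say, we get an example with bounded curvature. The phenomenon is also typical. Let $\h$ be the space of Cartan--Hadamard metrics on $\BR^3$, written in normal coordinates at the origin, with the topology of smooth convergence on compact sets.

\begin{thm}\label{generic}
The metrics with no properly embedded area minimizing surface and no properly embedded least area plane form a residual, hence dense, subset of $\h$.
\end{thm}

Our use of area comparison follows the nonexistence argument of \cite{Co1}. There, an area minimizing surface in $\BH^2\times\BR$ is translated off to infinity, where it becomes a union of walls over geodesics. A competitor built from walls and caps then rules out the configurations called {\em skinny}. We use two similar moves, but we design the metric so that no configuration survives.

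First, we give the manifold a conical end over a round sphere. At infinity a minimizing surface becomes a single wall over a great circle. Therefore it crosses the beginning of the end along a curve of bounded length, as measured in the round metric. Second, we attach this end to a given ball through a very thin collar, using a mixing diffeomorphism of the sphere. Seen from the ball, each side of such a curve is then evenly spread over the boundary sphere. It is cheaper to run a wall through the collar and cap it off along that sphere than to pass deep into the ball. So the ball is {\em shielded} from minimizing surfaces, and we repeat the construction on larger and larger balls.

The collar is a variant of the warping trick of Farrell and Jones \cite{FJ}. Cones at infinity were used to exclude area minimizing hypersurfaces in nonnegative Ricci curvature in \cite{DJX}.

Section 2 contains the definitions and some standard tools. In Section 3 we construct the shields, and in Section 4 we prove Theorems \ref{main} and \ref{generic}. Section 5 lists some consequences, and the cases that our method leaves open.

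\section{Preliminaries}

\subsection{Metrics in Polar Form}

We identify $\BR^3-\{0\}$ with $(0,\infty)\times S^2$. Then $\h$ is the set of smooth metrics on $\BR^3$ with $K\leq0$ of the form $g=dr^2+g_r$, where $g_r$ is a family of metrics on $S^2$. Such metrics are complete, and $r$ is the distance to the origin. Every Cartan--Hadamard $3$-manifold is isometric to one of them.

By Hessian comparison, the shape operator $W=\frac12g_r^{-1}\partial_rg_r$ of $S_r$ satisfies $W\geq1/r$. Hence {\em $g_r$ increases with $r$}, and $g$ dominates the Euclidean metric. It follows that $\h$ is closed in the Fr\'echet space of symmetric $2$-tensors, so it is a Baire space.

We call a metric $\gamma$ on $S^2$ {\em round} if it has constant curvature $1$. The sectional curvatures of $dr^2+f(r)^2\gamma$ then lie between $-f''/f$ and $(1-f'^2)/f^2$. So they are nonpositive where $f''\geq0$ and $f'\geq1$.

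\begin{defn}[Conical End]
A metric $g\in\h$ has a {\em conical end} if $g=d\rho^2+\lambda^2\rho^2\gamma$ for $\rho\geq\rho_0>0$. Here $\rho=r-c$ for a constant $c$, $\lambda\geq1$ is a constant, and $\gamma$ is round.
\end{defn}

\begin{lem}\label{curv}
Let $g=dr^2+g_r$ be any metric, let $\varphi=\varphi(r)\geq0$, and put $g^\varphi=dr^2+e^{2\varphi}g_r$. Let $X,Y$ be a $g_r$-orthonormal basis. The $g^\varphi$-curvature of the plane spanned by $X$ and $\cos\alpha\,\partial_r+e^{-\varphi}\sin\alpha\,Y$ equals
\begin{equation}\label{curveq}
\begin{split}
Q&-\cos^2\alpha\,\big(\varphi''+2\varphi'g(WX,X)+\varphi'^2\big)\\
&-\sin^2\alpha\,\big((1-e^{-2\varphi})\det W+\varphi'\operatorname{tr}W+\varphi'^2\big),
\end{split}
\end{equation}
where $Q=\mathrm{Rm}_g(X,Z,Z,X)$ and $Z=\cos\alpha\,\partial_r+e^{-\varphi}\sin\alpha\,Y$. In particular, if $g\in\h$ and $\varphi,\varphi',\varphi''\geq0$, then $g^\varphi$ has $K\leq-\varphi'^2$.
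\end{lem}

\begin{proof}
The new shape operator is $W+\varphi'$, and the connection on each sphere does not change. We compare the curvature components in the orthonormal frames $(\partial_r,X,Y)$ and $(\partial_r,e^{-\varphi}X,e^{-\varphi}Y)$. By the Riccati equation, the radial component decreases by $\varphi''+2\varphi'g(WX,X)+\varphi'^2$. By the Codazzi equation, the mixed component is multiplied by $e^{-\varphi}$. By the Gauss equation, the tangential component $K_{XY}$ becomes $e^{-2\varphi}(K_{XY}+\det W)-\det(W+\varphi')$. Adding these gives (\ref{curveq}).

Every plane has the stated form for some $X,Y,\alpha$. If $g\in\h$, then $Q\leq0$ and $W\geq0$, which gives the last assertion.
\end{proof}

\subsection{Minimizing Surfaces}

Let $g\in\h$, and let $U$ be $\BR^3$ or a ball $B_T$.

\begin{defn}[Minimizing Surface]
Let $\Sigma\subset U$ be a connected, smooth, properly embedded surface without boundary. It is {\em area minimizing} if each compact subsurface has least area among the integral currents in $U$ with the same boundary. It is a {\em least area plane} if $\Sigma$ is homeomorphic to $\BR^2$ and each compact subdisk has least area among the Lipschitz disks in $U$ with the same boundary. In either case we call $\Sigma$ {\em minimizing in $U$}.
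\end{defn}

We use the following standard facts \cite{Si}. An area minimizing surface bounds a set of least perimeter. Conversely, the support of an area minimizing $2$-cycle in $U$, with $\BZ$ or $\BZ_2$ coefficients, is smooth, and its components are area minimizing surfaces. Boundaries of sets of least perimeter subconverge smoothly, with multiplicity one, to a boundary of the same kind. This remains true if the metrics vary and converge smoothly. Finally, minimizing surfaces of both kinds are two-sided and stable, so they satisfy Schoen's interior curvature estimates \cite{Sc}.

\begin{lem}\label{basic}
Let $\Sigma$ be minimizing in $U$, and let $p\in\Sigma$. Let $t>r(p)$ be a regular value of $r|_\Sigma$ with $\overline{B}_t\subset U$, and let $\Sigma_t$ be the component of $\Sigma\cap\overline{B}_t$ containing $p$.
\begin{enumerate}
\item[(a)] $\Sigma_t$ divides $\overline{B}_t$ into two regions. Each meets $S_t$ in a domain with boundary $\partial\Sigma_t$. If $\Sigma$ is a least area plane, then $\Sigma_t$ and these two domains are disks.
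\item[(b)] $\Area(\Sigma_t\cap B_s)\leq(s/t)^2\Area(S_t)$ for $s\leq t$.
\item[(c)] If $r(p)+1\leq t$, the part of $\Sigma_t$ within distance $1$ of $p$ has area at least $\pi$.
\end{enumerate}
Also, for $B_{T'}\subset U$, each component of $\Sigma\cap B_{T'}$ is minimizing in $B_{T'}$.
\end{lem}

\begin{proof}
The surface $\Sigma_t$ separates because the ball is simply connected. The function $r^2$ is strictly subharmonic on $\Sigma$. So if $\Sigma$ is a plane, a Jordan curve in $\Sigma$ which lies in a ball about the origin bounds a subdisk of $\Sigma$ in the same ball. This gives (a) and the last assertion.

Comparison with a domain from (a) gives $\Area(\Sigma_t)\leq\Area(S_t)$. In a Cartan--Hadamard manifold, the area of a minimal surface in a ball of radius $s$, divided by $s^2$, is nondecreasing as long as the ball misses the boundary. Applied at the origin this gives (b), and applied at $p$ it gives (c).
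\end{proof}

The next lemma turns a statement about complete surfaces into one about a compact region.

\begin{lem}\label{open}
Suppose that $g\in\h$ has a conical end, and that no minimizing surface in $(\BR^3,g)$ meets $\overline{B}_R$. Then there are $T>R+1$ and a neighborhood $\U$ of $g$ in $\h$ such that, for $h\in\U$, no minimizing surface in $(B_T,h)$ meets $\overline{B}_R$.
\end{lem}

\begin{proof}
Otherwise there are $h_k\to g$, $T_k\to\infty$, and surfaces $\Sigma^k$ minimizing in $(B_{T_k},h_k)$ with points $p_k\in\Sigma^k\cap\overline{B}_R$. We may assume that $p_k\to p$. If infinitely many $\Sigma^k$ are area minimizing, compactness gives an area minimizing surface in $(\BR^3,g)$ through $p$, a contradiction.

So let all $\Sigma^k$ be least area planes. They are simply connected and have nonpositive Gauss curvature. By Gauss--Bonnet, the exponential map of $\Sigma^k$ at $p_k$ embeds the disk of radius $T_k-R$. By the curvature estimates, these maps subconverge smoothly to a complete minimal immersion $X:\BR^2\to(\BR^3,g)$ with $X(0)=p$. Each compact subdisk has least area, since a better competitor plus a thin annulus would be a better competitor for $\Sigma^k$.

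Since the end is conical, $\Area(S_t)\leq Ct^2$ for large $t$. Any compact disk containing $0$ is a limit of subsets of $\Sigma^k_t$ once $t$ is large. So Lemma \ref{basic}(b) shows that $X^{-1}(B_s)$ has area at most $Cs^2$. Intrinsic unit disks have area at least $\pi$, and hence $X$ is proper.

As $X$ is a limit of embeddings, two of its sheets which meet do not cross, and so they coincide by the maximum principle. Thus $X$ is a finite covering of a properly embedded noncompact surface. The fundamental group of that surface is both finite and free, so $X$ is an embedding. We have found a least area plane through $p$, again a contradiction.
\end{proof}

\subsection{Mixing}

Katok \cite{Ka} proved that a closed connected surface with a smooth positive measure $\sigma$ has a smooth $\sigma$-preserving diffeomorphism which is Bernoulli, and hence mixing. We need the following consequence.

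\begin{lem}\label{mix}
Let $\beta$ be a metric on $S^2$ with area measure $\sigma$, and let $L,\e>0$. There is a round metric $\gamma$ on $S^2$ such that
$$\sigma(D\cap A)\leq\frac{\sigma(D)\,\sigma(A)}{\sigma(S^2)}+\e$$
for all smooth domains $D,A\subset S^2$ such that $\partial D$ has $\beta$-length at most $L$ and $\partial A$ has $\gamma$-length at most $4\pi$.
\end{lem}

\begin{proof}
Fix a round metric $\gamma_0$ and a $\sigma$-preserving mixing diffeomorphism $\Psi$. For measurable sets $D$ and $A_0$,
$$\sigma(D\cap\Psi^{-k}A_0)\to\sigma(D)\sigma(A_0)/\sigma(S^2).$$
Both sides are Lipschitz functions of the indicator functions of $D$ and $A_0$ in $L^1(\sigma)$, uniformly in $k$. By the compactness theorem for $BV$ functions, the sets $D$ of $\beta$-perimeter at most $L$ and the sets $A_0$ of $\gamma_0$-perimeter at most $4\pi$ form compact families in $L^1(\sigma)$. So the convergence is uniform on these families. Take $k$ large and $\gamma=(\Psi^k)^*\gamma_0$, and apply the estimate to $A_0=\Psi^k(A)$.
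\end{proof}

\section{Shielding a Ball}

We first show that any round metric can be attached to any ball through an arbitrarily thin collar, while the size of the spheres in the collar stays bounded.

\begin{lem}[Thin Collars]\label{collar}
Let $g\in\h$, let $b>0$, and let $\gamma$ be a round metric. There are constants $\Lambda\geq1$ and $s_0<4$ with the following property. For every $a\geq1$ there is $g^a\in\h$ which equals $g$ on $B_b$ and satisfies
$$g^a=dr^2+\Lambda^2(s-s_0)^2\gamma\quad\text{for }s\geq4,\qquad\text{where }s=a(r-b).$$
The constants, and $g^a$ outside $B_b$, depend only on $a$, $\gamma$ and the family $(g_{b+t})_{0\leq t\leq3}$. The constants do not depend on $a$.
\end{lem}

\begin{proof}
Fix a smooth convex function $\theta$ with $\theta(s)=0$ for $s\leq0$ and $\theta(s)=s-1$ for $s\geq2$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ for $s\leq2$ and to $1$ for $s\geq3$. For $N\geq1$ and $s\leq3$, put
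$$\widehat g_r=(1-\chi(s))g_r+\chi(s)\gamma,\qquad\varphi=N\theta(s),\qquad g^a=dr^2+e^{2\varphi}\,\widehat g_r.$$
For $s\leq2$ we have $K\leq0$, by the last assertion of Lemma \ref{curv}.

For $2\leq s\leq3$, the metric $dr^2+\widehat g_r$ has shape operator bounded by $Ca$ and curvature tensor bounded by $Ca^2$, where $C$ is independent of $a$ and $N$. Here $\varphi'=Na$ and $\varphi''=0$. By (\ref{curveq}),
$$K\leq(C'+C'N-N^2)\,a^2,$$
where $C'$ is also independent of $a$ and $N$. Fix $N$ so that the right side is negative.

For $s\geq3$, put $g^a=dr^2+F(s)^2\gamma$. Here $F$ is a smooth convex function which equals $e^{N(s-1)}$ near $s=3$ and is affine for $s\geq4$. Since $aF'\geq1$, we have $K\leq0$. Write $F(s)=\Lambda(s-s_0)$ for $s\geq4$.
\end{proof}

The metric $g^a$ has a conical end with $\rho=(s-s_0)/a$, $\lambda=a\Lambda$ and $\rho_0=(4-s_0)/a$. As $a\to\infty$ the cone opens up. It is essential that the bound in the next lemma does not depend on $\lambda$.

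\begin{lem}[One Wall at Infinity]\label{wall}
Suppose that $g\in\h$ equals $d\rho^2+\lambda^2\rho^2\gamma$ for $\rho\geq\rho_0$, with $\gamma$ round. Let $\Sigma$ be minimizing in $\BR^3$. Then there is a regular value $\rho_1\in(\rho_0,2\rho_0)$ of $\rho|_\Sigma$ such that $\Sigma\cap\{\rho=\rho_1\}$ has $\gamma$-length at most $4\pi$.
\end{lem}

\begin{proof}
For regular values $t>\rho_0$, put
$$m(t)=\frac t2\int_{\Sigma\cap\{\rho=t\}}|\nabla^\Sigma\rho|.$$
The Hessian of $\rho^2/2$ on the end is $g$. Applying the divergence theorem on $\Sigma$ to $\rho\,\partial_\rho$ and to $\rho^{-1}\partial_\rho$, we get for $t'<t$
\begin{align}
m(t)-m(t')&=\Area(\Sigma\cap\{t'<\rho<t\}),\label{m1}\\
\frac{m(t)}{t^2}-\frac{m(t')}{t'^2}&=\int_{\Sigma\cap\{t'<\rho<t\}}\frac{1-|\nabla^\Sigma\rho|^2}{\rho^2}.\label{m2}
\end{align}
The sets $\Sigma_t$ of Lemma \ref{basic} exhaust $\Sigma$, so part (b) of that lemma gives $\Area(\Sigma\cap B_s)\leq Cs^2$. Hence $m(t)/t^2$ increases to a finite limit $\Theta$, and the integral in (\ref{m2}) converges at infinity.

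Now shrink $\Sigma$ by the dilations of the cone, with factors tending to $0$. By the area bound and the curvature estimates, every such sequence has a subsequence which converges smoothly away from the vertex, with finite multiplicity, to a properly embedded minimal surface. By (\ref{m2}), the limit is tangent to $\partial_\rho$. So it is the cone over a union of disjoint simple closed geodesics of $\gamma$. Any two great circles meet. Therefore the limit is the cone over one great circle, with some multiplicity $k\geq0$, and $\Theta=k\pi\lambda$.

We claim that $k\leq1$. If $\Sigma$ is area minimizing, the convergence has multiplicity one. Suppose that $\Sigma$ is a least area plane. For all large $t$, it meets $\{\rho=t\}$ transversally in an embedded $k$-fold cover of a great circle, that is, in $k$ circles. So $\Sigma$ has $k$ ends, and $k=1$.

Thus $m(t)\leq\pi\lambda t^2$, and (\ref{m1}) gives
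$$\Area(\Sigma\cap\{\rho_0<\rho<2\rho_0\})\leq4\pi\lambda\rho_0^2.$$
Let $l(t)$ be the $\gamma$-length of $\Sigma\cap\{\rho=t\}$. Its $g$-length is $\lambda t\,l(t)$, so the coarea formula gives $\int_{\rho_0}^{2\rho_0}t\,l(t)\,dt\leq4\pi\rho_0^2$. Hence $l(t)\leq4\pi$ on a set of positive measure, and this set contains a regular value.
\end{proof}

We can now construct the shield.

\begin{thm}[Shield]\label{shield}
Let $g\in\h$ and $R>1$. There is $g'\in\h$ with a conical end, equal to $g$ on $B_R$, such that no minimizing surface in $(\BR^3,g')$ meets $\overline{B}_{R-1}$. The family $(g'_{R+t})_{t\geq0}$ depends only on the family $(g_{R+t})_{0\leq t\leq4}$.
\end{thm}

\begin{proof}
In Step 1 we choose the metric. We then suppose that a minimizing surface meets $\overline{B}_{R-1}$, and we bound the area of a piece of it from above in Step 2 and from below in Step 3.

\step{Step 1:} The metric.

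Put $\e=1/2$, and let $\sigma$ be the area measure of $g_R$. We make the following choices, in this order.
\begin{itemize}
\item Choose $\delta\in(0,1)$ so that every measurable $A\subset S^2$ has $g_{R+\delta}$-area at most $\sigma(A)+\e$. Put $b=R+\delta$ and $L=(\sigma(S^2)+2\e)/\delta$.
\item Let $\gamma$ be given by Lemma \ref{mix} for $\beta=g_R$, $L$ and $\e$.
\item Let $\Lambda$ and $s_0$ be given by Lemma \ref{collar} for $b$ and $\gamma$. Put $s_1=8-s_0$.
\item Choose $a\geq1$ so that $4\pi\Lambda(s_1-s_0)s_1/a\leq\e$.
\end{itemize}
Let $g'=g^a$. These choices involve only $(g_{R+t})_{0\leq t\leq4}$.

Suppose that $\Sigma$ is minimizing in $(\BR^3,g')$ and contains a point $p\in\overline{B}_{R-1}$. The range $\rho_0<\rho<2\rho_0$ in the end of $g'$ is the range $4<s<s_1$. By Lemma \ref{wall}, there is a regular value $r_1\in(b,b+s_1/a)$ such that $\Sigma\cap S_{r_1}$ has $\gamma$-length at most $4\pi$.

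Let $\Sigma'$ be the component of $\Sigma\cap\overline{B}_{r_1}$ containing $p$. It divides $\overline{B}_{r_1}$ into two regions. Let $E$ be one of them, and let $A\subset S^2$ be its trace on $S_{r_1}$. We choose $E$ so that
\begin{equation}\label{half}
\sigma(A)\leq\tfrac12\sigma(S^2).
\end{equation}

\step{Step 2:} $\Area(\Sigma')\leq\sigma(A)+2\e$.

Consider the surface
$$\big([b,r_1]\times\partial A\big)\cup\big(\{b\}\times A\big),$$
which consists of a wall through the collar and a cap on $S_b$. It has the same boundary as $\Sigma'$. If $\Sigma$ is a least area plane, it is a disk by Lemma \ref{basic}(a). So in both cases its area is at least $\Area(\Sigma')$.

The cap has area at most $\sigma(A)+\e$, by the choice of $\delta$. Since $g'_r$ increases with $r$, we have $g'_r\leq\Lambda^2(s_1-s_0)^2\gamma$ along the wall. The wall has height at most $s_1/a$, and $\partial A$ has $\gamma$-length at most $4\pi$. So the wall has area at most $\e$, by the choice of $a$.

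\step{Step 3:} $\Area(\Sigma')\geq\sigma(A)+\pi-2\e$.

By Step 2, (\ref{half}) and the coarea formula, there is a regular value $r_2\in(R,b)$ such that $\Sigma'\cap S_{r_2}$ has length at most $L$. Let $D\subset S^2$ be the trace of $E$ on $S_{r_2}$. Since $g_{r_2}\geq g_R$, the $g_R$-length of $\partial D$ is at most $L$. By Lemma \ref{mix} and (\ref{half}),
$$\sigma(D\cap A)\leq\tfrac12\sigma(D)+\e.$$
Therefore the symmetric difference satisfies
$$\sigma(D\triangle A)=\sigma(A)+\sigma(D)-2\sigma(D\cap A)\geq\sigma(A)-2\e.$$

If $x\in D\triangle A$, then exactly one endpoint of the segment $[r_2,r_1]\times\{x\}$ lies in $E$, so the segment meets $\Sigma'$. The radial projection from $\BR^3-B_R$ to $(S^2,g_R)$ is $1$-Lipschitz. Hence
$$\Area(\Sigma'-B_{r_2})\geq\sigma(D\triangle A)\geq\sigma(A)-2\e.$$
The unit ball about $p$ lies in $B_{r_2}$, so Lemma \ref{basic}(c) gives $\Area(\Sigma'\cap B_{r_2})\geq\pi$. Step 3 follows by adding the two estimates.

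\medskip
Steps 2 and 3 give $\pi\leq4\e=2$, a contradiction.
\end{proof}

\section{Metrics without Minimizing Surfaces}

We begin with the generic statement.

\begin{proof}[Proof of Theorem \ref{generic}]
For $j\geq1$, let $\U_j$ be the interior of the set of metrics in $\h$ for which no minimizing surface in $\BR^3$ meets $\overline{B}_j$. Given $g\in\h$ and $R\geq j+1$, Theorem \ref{shield} gives a metric $g'$ which equals $g$ on $B_R$. By Lemma \ref{open} and the last assertion of Lemma \ref{basic}, $g'\in\U_j$. Letting $R\to\infty$, we see that $\U_j$ is dense. So $\bigcap_j\U_j$ is residual, and its members have no minimizing surface.
\end{proof}

To prove the main theorem, we must also control the size and the sign of the curvature.

\begin{proof}[Proof of Theorem \ref{main}]
For $g\in\h$ and $r>0$, put
$$q_g(r)=\max\Big\{r^2\max_{S_r}|K|,\ r^{-2}\Area(S_r)\Big\}.$$
If $g$ has a conical end, then $q_g$ is bounded.

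\step{Step 1:} Let $g\in\h$ have a conical end, with $\rho=r-c$. There is a constant $C$ such that for all large $\ell$ we can find $g'\in\h$ with a conical end and the following properties:
\begin{itemize}
\item $g'=g$ on $B_{2\ell+c}$, and $q_{g'}(r)\leq C$ for $r\geq2\ell+c$.
\item No minimizing surface in $(\BR^3,g')$ meets $\overline{B}_{\ell+c}$.
\end{itemize}

Indeed, apply Theorem \ref{shield} to $\ell^{-2}g$, written in normal coordinates, with $R=2+c/\ell$. For large $\ell$, the family on which the construction depends is $\lambda^2(2+t)^2\gamma$, $0\leq t\leq4$. It does not depend on $\ell$. So the new metric outside $B_R$ is one fixed metric on $[0,\infty)\times S^2$ with a conical end. For this metric, $|K|\leq C_1(1+t)^{-2}$, and the sphere at level $t$ has area at most $C_1(1+t)^2$. Since $r=R+t$ is comparable to $1+t$, we get the claim by scaling back.

\step{Step 2:} Let $g\in\h$ have a conical end, and let $0<T<T'$. There are metrics $h^\e\in\h$ with conical ends such that:
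\begin{itemize}
\item $h^\e=g$ on $\overline{B}_T$, and $h^\e$ has $K<0$ for $T<r\leq T'$.
\item As $\e\to0$, we have $h^\e\to g$ in $\h$, and $\sup q_{h^\e}$ stays bounded.
\end{itemize}

Take a smooth convex function $\psi$ with $\psi=0$ on $[0,T]$ and $\psi'>0$ on $(T,\infty)$. By Lemma \ref{curv}, the metric $g^{\e\psi}$ has $K<0$ for $r>T$. Choose $T''>T'$ inside the conical end. For $r\geq T''$ this metric is $dr^2+f_\e^2\gamma$, where $f_\e=\lambda(r-c)e^{\e\psi}$ is convex and $f_\e'\geq1$.

Let $\eta\geq0$ be a fixed smooth function, equal to $1$ for $r\leq T''+1$ and to $0$ for $r\geq T''+2$. Replace $f_\e$ by the function which agrees with it near $T''$ and has second derivative $\eta f_\e''$. The resulting metric $h^\e$ has $K\leq0$. It is conical for $r\geq T''+2$, with parameters tending to $\lambda$ and $c$. Step 2 follows.

\step{Step 3:} The induction.

Let $h_0=dr^2+f(r)^2\gamma_0$, where $\gamma_0$ is the standard metric and $f$ is convex, equal to $\sinh r$ on $[0,2]$, and eventually affine. Put $T_0=1$, and fix $r_0>0$ with $q_{h_0}<\omega$ on $[r_0,\infty)$. We construct metrics $h_j\in\h$ with conical ends, and radii $T_{j+1}>T_j+1$, such that:
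\begin{enumerate}
\item $h_j$ has $K<0$ on $\overline{B}_{T_j}$, and $q_{h_j}<\omega$ on $[r_0,\infty)$.
\item $h_{j+1}=h_j$ on $\overline{B}_{T_j}$.
\item No minimizing surface in $(B_{T_{j+1}},h_{j+1})$ meets $\overline{B}_{T_j}$.
\end{enumerate}

Given $h_j$ and $T_j$, apply Step 1 to $h_j$. Take $\ell$ so large that $\ell+c>T_j$ and $\omega>C$ on $[2\ell+c,\infty)$. The resulting metric $g'$ agrees with $h_j$ on $\overline{B}_{T_j}$ and satisfies $q_{g'}<\omega$ on $[r_0,\infty)$. Lemma \ref{open}, applied to $g'$ and $R=T_j$, gives a radius $T_{j+1}$ and a neighborhood $\U$ of $g'$.

Now apply Step 2 to $g'$, with $T=T_j$ and $T'=T_{j+1}$. For small $\e$ we have $h^\e\in\U$. We also have $q_{h^\e}<\omega$ on $[r_0,\infty)$, because $q_{h^\e}$ is uniformly bounded and converges to $q_{g'}$ on compact intervals, while $\omega\to\infty$. Put $h_{j+1}=h^\e$.

By (2), there is a metric $g\in\h$ which equals $h_j$ on $\overline{B}_{T_j}$ for every $j$. By (1), it has $K<0$ everywhere and satisfies the stated bounds for $r\geq r_0$.

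Let $\Sigma$ be a minimizing surface in $(\BR^3,g)$. It meets $\overline{B}_{T_j}$ for some $j$. Each component of $\Sigma\cap B_{T_{j+1}}$ is minimizing in $B_{T_{j+1}}$, which contradicts (3). The same argument applies to a compact area minimizing surface, or an embedded least area disk, with boundary outside $\overline{B}_{T_{j+1}}$, and shows that it misses $\overline{B}_{T_j}$. This completes the proof.
\end{proof}

\section{Final Remarks}

\subsection{Consequences}

In the manifold of Theorem \ref{main}, every area minimizing $2$-cycle with $\BZ$ or $\BZ_2$ coefficients is zero. So the asymptotic Plateau problem for such cycles has no solution for any nonempty set at infinity, whichever compactification is used. Every entire function of least gradient is constant, since its superlevel sets have least perimeter. There is also no smooth foliation by properly embedded minimal surfaces, since the unit normal field would calibrate the leaves.

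\subsection{Higher Dimensions}

Our results are for dimension three only. The main use of the dimension is in Lemma \ref{wall}, where we need a bound on the length of embedded closed geodesics in the round $2$-sphere. The round $3$-sphere contains embedded minimal surfaces of arbitrarily large area, so that argument does not extend.

\begin{question}
For $n\geq4$, does every Cartan--Hadamard $n$-manifold contain a complete area minimizing hypersurface?
\end{question}

\subsection{Stronger Curvature Bounds}

The construction needs long, almost conical regions, so our metrics do not satisfy $K\leq-1$. It also needs collars of increasing sharpness, which is why $\omega$ must be unbounded.

\begin{question}
Does a Cartan--Hadamard $3$-manifold contain at least one complete area minimizing surface if $K\leq-1$? Does it if $K\geq-C/r^2$?
\end{question}

\begin{thebibliography}{CHR}

\bibitem[An1]{An1} M. T. Anderson, {\em Complete minimal varieties in hyperbolic space}, Invent. Math. {\bf 69} (1982), 477--494.

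\bibitem[An2]{An2} M. T. Anderson, {\em Complete minimal hypersurfaces in hyperbolic $n$-manifolds}, Comment. Math. Helv. {\bf 58} (1983), 264--290.

\bibitem[ATU]{ATU} M. Arnaudon, A. Thalmaier and S. Ulsamer, {\em Existence of non-trivial harmonic functions on Cartan--Hadamard manifolds of unbounded curvature}, arXiv:0802.0966.

\bibitem[BL]{BL} V. Bangert and U. Lang, {\em Trapping quasiminimizing submanifolds in spaces of negative curvature}, Comment. Math. Helv. {\bf 71} (1996), 122--143.

\bibitem[Bo]{Bo} A. Borb\'ely, {\em The nonsolvability of the Dirichlet problem on negatively curved manifolds}, Differential Geom. Appl. {\bf 8} (1998), 217--237.

\bibitem[CCE]{CCE} A. Carlotto, O. Chodosh and M. Eichmair, {\em Effective versions of the positive mass theorem}, Invent. Math. {\bf 206} (2016), 975--1016.

\bibitem[CHR]{CHR} J.-B. Casteras, I. Holopainen and J. Ripoll, {\em Convexity at infinity in Cartan--Hadamard manifolds and applications to the asymptotic Dirichlet and Plateau problems}, arXiv:1507.07311.

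\bibitem[Co1]{Co1} B. Coskunuzer, {\em Asymptotic Plateau problem in $\BH^2\times\BR$}, arXiv:1604.01498.

\bibitem[Co2]{Co2} B. Coskunuzer, {\em Asymptotic Plateau problem in $\BH^2\times\BR$: tall curves}, arXiv:2006.01669.

\bibitem[DJX]{DJX} Q. Ding, J. Jost and Y. L. Xin, {\em Existence and non-existence of area-minimizing hypersurfaces in manifolds of non-negative Ricci curvature}, Amer. J. Math. {\bf 138} (2016), 287--327.

\bibitem[FJ]{FJ} F. T. Farrell and L. E. Jones, {\em Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. {\bf 2} (1989), 899--908.

\bibitem[Ga]{Ga} D. Gabai, {\em On the geometric and topological rigidity of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. {\bf 10} (1997), 37--74.

\bibitem[Ka]{Ka} A. Katok, {\em Bernoulli diffeomorphisms on surfaces}, Ann. of Math. {\bf 110} (1979), 529--547.

\bibitem[La]{La} U. Lang, {\em The asymptotic Plateau problem in Gromov hyperbolic manifolds}, Calc. Var. Partial Differential Equations {\bf 16} (2003), 31--46.

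\bibitem[RT]{RT} J. Ripoll and F. Tomi, {\em Complete minimal discs in Hadamard manifolds}, arXiv:1409.0138.

\bibitem[Sc]{Sc} R. Schoen, {\em Estimates for stable minimal surfaces in three dimensional manifolds}, Seminar on Minimal Submanifolds, Ann. of Math. Stud. {\bf 103} (1983), 111--126.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, {\em Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, Seminar on Differential Geometry, Ann. of Math. Stud. {\bf 102} (1982), 209--228.

\bibitem[Si]{Si} L. Simon, {\em Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. {\bf 3}, 1983.

\bibitem[So]{So} T. Soma, {\em Existence of least area planes in hyperbolic $3$-space with co-compact metric}, Topology {\bf 43} (2004), 705--716.

\end{thebibliography}

\end{document}
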